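\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\title[Genus one curves on Severi--Brauer varieties]{The rationality problem for genus one curves on Severi--Brauer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert schemes; division algebras; $R$-equivalence; modular curves}
\subjclass{14E08; 14C05; 14H52; 16K20}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\HH}{\mathrm{H}}
\newcommand{\SB}{\mathbf{SB}}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\cEll}{\overline{\mathrm{Ell}}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Pic}{\mathrm{Pic}}
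\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\begin{abstract}
We prove that the variety of genus one normal curves on a generic Severi--Brauer variety of degree $n$ is not retract rational for any $n\geq 7$, whereas it is stably rational for $n\leq 5$. The same holds for the symbol algebra $(a,b)$ of degree $n$ over $\CC(a,b)$, where the rational points of this variety are Zariski dense. The obstruction is an infinite set of $R$-equivalence classes, which we separate using modular curves.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Clark and Saltman asked whether every Severi--Brauer variety $X$ receives a morphism from a smooth curve of genus one. When $X$ has dimension $n-1$, the natural candidates are the curves on $X$ that become elliptic normal curves of degree $n$ over an algebraic closure. They form a smooth and geometrically unirational variety $\Ell_n(X)$. For $n\leq 5$, de Jong and Ho \cite{dJH} found such curves by twisting the classical equations of an elliptic normal curve. These equations have free coefficients, and in fact they make $\Ell_n(X)$ stably rational. In genus zero, Koll\'ar \cite{Kol18} has determined the stable birational types of the moduli spaces of curves on $X$ in every dimension.

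For larger $n$, Antieau and Auel \cite{AA} split cyclic algebras of certain small degrees by genus one curves, and Antieau, Auel, and Scavia \cite{AAS} use the variety $\Ell_n(X)$ to split Brauer classes over number fields. On the other hand, Reichstein and Scavia \cite{RS} found Brauer classes, of index a proper prime power, that no genus one curve splits. For these classes $\Ell_n(X)$ has no rational point at all. This leaves the rationality problem: for which $n$ can the genus one normal curves on $X$ be parametrized rationally, if only in the weak sense of retract rationality? A positive answer for the generic $X$ would settle the question of Clark and Saltman in degree $n$. As far as we know, no obstruction had been found for any prime $n$, or for any $X$ that does contain such a curve.

Here we solve this problem for the generic $X$, in characteristic zero, for all $n\neq 6$. The variety $\Ell_n(X)$ is stably rational if $n\leq 5$ and it is not retract rational if $n\geq 7$ (Corollary \ref{cor: generic}). The negative result is not caused by a shortage of rational points. It holds for every algebra that is totally ramified in the sense of Definition \ref{defn: ram}, such as the symbol algebra $(a,b)$ over $\CC(a,b)$ or a suitable cyclic algebra over $\QQ(t)$. For these algebras we show that a smooth compactification of $\Ell_n(X)$ has infinitely many $R$-equivalence classes over some extension of the base field (Theorem \ref{thm: main}). If $n=11$ or $n\geq 13$, then this happens over $\CC(a,b)$ itself, for curves of any degree divisible by $n$, and weak approximation fails (Corollary \ref{cor: symbol}). We do not settle the case $n=6$, and we do not decide whether the generic $X$ of prime degree $n\geq 7$ contains a genus one curve.

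The proof is by specialization. A valuation with value group $\ZZ^2$ breaks a rational curve in $\Ell_n(X)$ into a chain of lines over the residue field. Each line enlarges the value group by only a cyclic quotient, so the algebra keeps a residue of order $n$ along the whole chain. This forces a point of order $n$ on the reduced Jacobian, and so maps the line to the modular curve $X_1(n)$ (Lemma \ref{lem: reduction}). When $X_1(n)$ has positive genus these maps are constant. For $n=7,8,9,10,12$ they need not be, but they satisfy a reciprocity law (Lemma \ref{lem: recip}). This law involves the \'etale covers of $X(n)$ that are abelian over $X_1(n)$, and nontrivial covers of this kind first appear at $n=7$.

Several of the ingredients have precedents. Koll\'ar \cite{Kol04} used specialization to construct rationally connected varieties with infinitely many $R$-equivalence classes. The study of torsors over iterated Laurent series fields through their reduction goes back to Lang and Tate \cite{LT}, and these are also the fields used in \cite{RS}. The relation between $X_1(n)$ and the splitting of cyclic algebras is used in \cite{AA} to construct curves.

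Section \ref{sec: hilb} introduces the varieties $\Ell_d(X)$ and treats the low degrees. Section \ref{sec: R} contains the main theorem. The facts that we need about valuations are collected in Appendix \ref{sec: app}.\\

\noindent\textbf{Notation}. An integer $n\geq 3$ is fixed, and:
\begin{itemize}[leftmargin=*]
\item $\HH^i(-)$ is \'etale cohomology with coefficients in $\ZZ/n\ZZ$;
\item if a field $K$ contains a primitive $n$th root of unity $\zeta$, then $(c)\in \HH^1(K)$ is the Kummer class of $c\in K^\times$ and $(a,b)_\zeta$ is the symbol algebra of degree $n$;
\item if $K$ is a valued field, then $\OO_K$, $\Gamma_K$, and $\overline{K}$ are its valuation ring, value group, and residue field, and \textit{reduction} is the map $\PP^1(K)\rightarrow \PP^1(\overline{K})$.
\end{itemize}

\noindent\textbf{Conventions}. Our terminology is as follows:
\begin{itemize}[leftmargin=*]
\item the base field $k$ has characteristic zero, but residue fields may have positive characteristic;
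\item a variety is \textit{retract rational} if the identity map of some dense open subset factors through an open subset of an affine space;
\item for a proper variety $Y$, \textit{$R$-equivalence} on $Y(F)$ is generated by the relations $h(0)\sim h(\infty)$ for morphisms $h:\PP^1_F\rightarrow Y_F$.
\end{itemize}

\section{Hilbert schemes of genus one curves}\label{sec: hilb}
Let $A$ be a central simple $k$-algebra of degree $n$ and let $X=\SB(A)$. Let $d$ be a positive multiple of $n$, with $d=3$ if $n=3$. Write $H_d$ for the open subscheme of the Hilbert scheme of $\PP^{n-1}$ parametrizing smooth connected curves of genus one and degree $d$ that lie in no hyperplane.

\begin{defn}
We write $\Ell_d(X)$ for the twist of $H_d$ by the $\PGL_n$-torsor associated to $A$.
\end{defn}

This is an open subscheme of the twisted Hilbert scheme of \cite[Theorem 2.5]{Mac}. Its $F$-points are the curves $C\subset X_F$ that belong to $H_d$ over an algebraic closure of $F$.

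The normal bundle of a curve $C$ in $H_d$ is a quotient of $\OO_C(1)^{\oplus n}$, so it has no first cohomology and $H_d$ is smooth. Over an algebraically closed field, every line bundle of degree $d$ on an elliptic curve $(E,o)$ is a translate of $\OO(d\cdot o)$. Thus $H_d$ is the image of an open subset of the affine space parametrizing a Weierstrass equation together with $n$ sections of $\OO(d\cdot o)$. It follows that $\Ell_d(X)$ is geometrically integral and geometrically unirational. When $d=n$, it also follows that $\mathrm{Aut}(X)$ is transitive on the geometric fibers of the $j$-invariant.

Using resolution of singularities, we fix a smooth projective compactification $\cEll_d(X)$ of $\Ell_d(X)$ on which the $j$-invariant extends to a morphism
\[ j:\cEll_d(X)\rightarrow \PP^1_k.\]

Our supply of rational points comes from the following standard construction, cf.\ \cite{ON,AA}.

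\begin{lem}\label{lem: points}
Let $F/k$ be a field extension containing the $d$th roots of unity, and assume that $A_F\cong (a,b)_\zeta$. Let $E/F$ be an elliptic curve all of whose $d$-torsion is rational. Then there is a curve $C\in \Ell_d(X)(F)$ with $j(C)=j(E)$.
\end{lem}

\begin{proof}
Pick a primitive $d$th root of unity $\omega$ with $\omega^{d/n}=\zeta$. The symbol algebra $B=(a^{d/n},b)_\omega$ of degree $d$ is Brauer equivalent to $A_F$.

Embed $E$ in $\PP^{d-1}$ by $\OO(d\cdot o)$. The translations by a basis of $E[d]$ lift to matrices $M_1,M_2\in \GL_d(F)$ whose commutator is given by the Weil pairing. We choose the basis so that $M_1M_2=\omega M_2M_1$. The powers $M_i^d=\lambda_i$ are scalars, so the matrix algebra is presented as $(\lambda_1,\lambda_2)_\omega$. Acting by conjugation, the group $E[d]$ multiplies $M_1$ and $M_2$ by arbitrary pairs of $d$th roots of unity. By Kummer theory, the twists of the matrix algebra by $E[d]$-torsors are therefore the algebras $(\lambda_1c_1,\lambda_2c_2)_\omega$ with $c_1,c_2\in F^\times$. One of these is $B$, and the corresponding twist $C$ of $E$ lies in $\SB(B)$.

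If $d=n$ we are done. Otherwise, since $B$ and $A_F$ are Brauer equivalent, the linear projections $\SB(B)\dashrightarrow X_F$ are parametrized by an open subset of an $F$-vector space. A general projection embeds $C$ because $n\geq 4$.
\end{proof}

The next statement is implicit in the constructions of \cite{dJH}.

\begin{prop}\label{prop: low}
If $3\leq n\leq 5$, then $\Ell_n(X)$ is stably rational.
\end{prop}

\begin{proof}
If $n=3$, then $\Ell_3(X)$ is open in the anticanonical system $\PP^9$.

If $n=4$, then a curve in $H_4$ is the base locus of a unique pencil of quadrics. So $\Ell_4(X)$ is open in the twisted Grassmannian $\SB_2(B)$ of an algebra $B$ of degree $10$ whose class is $\pm2[A]$. The index of $B$ divides $\gcd(10,4)=2$. Hence the projective homogeneous variety $\SB_2(B)$ has a rational point, and so it is rational.

Let $n=5$. Write $V$ for the space of linear forms on $\PP^4$ and let $W$ be another vector space of dimension $5$. Over an algebraically closed field, every curve $C$ in $H_5$ is cut out by the $4\times 4$ Pfaffians of an element $\phi\in \Lambda^2W\otimes V$, which is unique up to $\GL(W)$, see \cite{BE,Fis}. The Pfaffians identify $\PP(W)$ with the projective space $\PP(I_2(C))$ of quadrics containing $C$. We get a bijective, hence birational, morphism from an open subset of $\PP(\Lambda^2W\otimes V)$ to the variety of pairs consisting of a curve $C$ and an isomorphism $\PP(W)\cong \PP(I_2(C))$. This morphism is equivariant for $\PGL(V)\times \PGL(W)$.

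Twist $\PP(V)$ by the torsor of $A$, and call the resulting Brauer class $\alpha$. Twist $\PP(W)$ so that its class is $2\alpha$, which is possible since the index of $2\alpha$ divides $5$. Then the twist of $\PP(\Lambda^2W\otimes V)$ has class $5\alpha=0$, so it is $\PP^{49}$. Over the function field of $\Ell_5(X)$, the twists of $\PP(W)$ and $\PP(I_2(C))$ both have class $2\alpha$, so they are isomorphic. Hence $\PP^{49}$ is birational to the product of $\Ell_5(X)$ with the automorphism group of a Severi--Brauer variety of dimension $4$. This group is open in $\PP^{24}$.
\end{proof}

Let $U$ be a nonempty open subset of a representation of $\PGL_n$ over $k$ such that there is a $\PGL_n$-torsor $U\rightarrow S$. The generic fiber of this torsor defines the \textit{generic Severi--Brauer variety} $X^{gen}_n$ of degree $n$ over $k(S)$. As in \cite[\S3]{Mac}, we use the versality of this family to compare the generic variety with all others.

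\begin{lem}\label{lem: versal}
If $\Ell_n(X_n^{gen})$ is retract rational, then $\Ell_n(X)$ is retract rational for every Severi--Brauer variety $X$ of degree $n$ over every field extension $F/k$.
\end{lem}

\begin{proof}
Let $\mathcal{Y}\rightarrow S$ be the twist of $H_n$ by $U$. Spreading out a retraction on the generic fiber gives a dense open $S'\subset S$, an open $\mathcal{Y}'\subset \mathcal{Y}_{S'}$ mapping onto $S'$, and a factorization over $S'$ of the identity of $\mathcal{Y}'$ through an open subset of $\mathbb{A}^N_{S'}$. The torsor associated to $X$ is the fiber of $U$ over some point of $S'(F)$, see \cite[Part I, \S5]{GMS}. Now restrict the factorization to this point.
\end{proof}

\section{\texorpdfstring{$R$}{R}-equivalence of genus one curves}\label{sec: R}
We keep the notation of Section \ref{sec: hilb} and assume that $n\geq 5$, except in Corollary \ref{cor: generic}.

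\begin{defn}\label{defn: ram}
Let $v$ be a valuation on $k$ whose value group is free of rank two and whose residue characteristic does not divide $6n$. We say that $A$ is \textit{totally ramified} at $v$ if it remains a division algebra over the strict henselization. A valued extension $F/k$ is \textit{admissible} if $F$ is henselian, $\Gamma_F=\Gamma_k$, and $\overline{F}$ contains an algebraically closed extension $\kappa$ of the residue field of $k$.
\end{defn}

Any extension of the residue field can be realized without changing the value group. So admissible extensions exist with any prescribed $\kappa\subset \overline{F}$.

Choose $a,b\in k^\times$ whose values form a basis of $\Gamma_k$. Over the strict henselization, the $n$-torsion of the Brauer group is cyclic and generated by $(a,b)_\zeta$, by Lemma \ref{lem: kunneth}. An element of order $m$ in this group is represented by a symbol algebra of degree $m$. So if $A$ is totally ramified and $F$ is admissible, then
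\begin{equation}\label{eq: symbol}
A_F\cong (a,b)_\zeta
\end{equation}
for some primitive $n$th root of unity $\zeta$. Since $-1$ is an $n$th power in $F$, this remains true after any monomial change of $(a,b)$ by a matrix in $\mathrm{SL}_2(\ZZ)$.

\begin{exmp}\label{exmp: ram}
Let $\kappa$ be algebraically closed of characteristic zero and let $k=\kappa(a,b)$. Then $A=(a,b)_\zeta$ is totally ramified at the valuation induced from $\kappa((a))((b))$, and this field is an admissible extension. By Lemma \ref{lem: points}, every value in $\kappa$ is the $j$-invariant of a $k$-point of $\Ell_n(X)$. The translates of these points by the $k$-points of the rational group $\mathrm{Aut}(X)$ are Zariski dense in $\Ell_n(X)$.

For another example, let $\ell\equiv 1 \pmod{6n}$ be a prime and let $\chi$ be a character of order $n$ of $\mathrm{Gal}(\QQ(\mu_\ell)/\QQ)$. The cyclic algebra $(\chi,t)$ over $\QQ(t)$ is totally ramified at the composite of the $t$-adic and $\ell$-adic valuations.
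\end{exmp}

Let $\kappa$ be an algebraically closed field in which $6n$ is invertible. Write $Y_1(n)$ for the fine moduli space over $\kappa$ of elliptic curves $E$ with a point $Q$ of order $n$. The choice of a second point $Q'\in E[n]$, whose Weil pairing with $Q$ is a fixed primitive $n$th root of unity, defines a connected $\ZZ/n\ZZ$-torsor $Y(n)\rightarrow Y_1(n)$. We denote its class by
\[\tau\in \HH^1(Y_1(n)).\]
Equivalently, $\tau$ is the class of the extension $0\rightarrow \langle Q\rangle\rightarrow E[n]\rightarrow \mu_n\rightarrow 0$. Let $X_1(n)$ and $X(n)$ be the smooth compactifications. Their genera and cusps are the same as over $\CC$, see \cite[Chapter 10]{KM}. In particular, $X_1(n)$ has positive genus if $n=11$ or $n\geq 13$, and $X(n)$ has genus at least $3$ if $n\geq 7$, see \cite[\S3.9]{DS}.

\begin{defn}\label{defn: link}
Let $k_0/\kappa$ be a field extension and let $u$ be the coordinate on $\PP^1_{k_0}$. A \textit{link} over $k_0$ is a point $y\in Y_1(n)(k_0(u))$ such that
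\[ e\cdot y^*\tau=0 \ \mbox{ in } \HH^1(k_0(u))\quad\mbox{and}\quad f\cdot (u)\cup y^*\tau=0\ \mbox{ in } \HH^2(k_0(u))\]
for some coprime integers $e$ and $f$. We extend $y$ to a morphism from $\PP^1_{k_0}$ to $X_1(n)$, and we call $y(0),y(\infty)\in X_1(n)(k_0)$ the \textit{ends} of the link.
\end{defn}

\begin{thm}\label{thm: main}
Let $A$ be a central simple $k$-algebra of degree $n$ that is totally ramified at some valuation, and let $X=\SB(A)$.
\begin{enumerate}[leftmargin=*]
\item\label{thm: seven} If $n\geq 7$, then $\cEll_n(X)(F)/R$ is infinite for some admissible extension $F/k$, and $\Ell_n(X)$ is not retract rational.
\item\label{thm: eleven} Suppose that $n=11$ or $n\geq 13$. Let $F/k$ be admissible with algebraically closed residue field $\kappa$, and let $d$ be a multiple of $n$ invertible in $\kappa$. Then reduction of the $j$-invariant induces a map
\[\cEll_d(X)(F)/R\rightarrow \PP^1(\kappa)\]
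whose image contains $\mathbb{A}^1(\kappa)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $F/k$ be admissible with residue field $k_0\supset \kappa$, and let $d$ be a multiple of $n$ invertible in $\kappa$. Put $Y=\cEll_d(X)$ and write $\rho:Y(F)\rightarrow \PP^1(k_0)$ for the reduction of $j$. Let $\approx$ be the equivalence relation on $\PP^1(k_0)$ generated by the relations $j(y(0))\approx j(y(\infty))$ for links $y$ over $k_0$. We begin by proving that
\begin{equation}\label{eq: claim}
\rho(p)\approx\rho(q)\quad \mbox{whenever $p,q\in Y(F)$ are $R$-equivalent.}
\end{equation}

We may assume that $p=h(0)$ and $q=h(\infty)$ for a morphism $h:\PP^1_F\rightarrow Y_F$. Let $t$ be the coordinate on $\PP^1_F$ and put $J=j\circ h\in \PP^1(F(t))$. Each $\gamma\in \Gamma_F\otimes \QQ$ defines a monomial valuation $w_\gamma$ on $F(t)$, and $J$ has a reduction $J_\gamma\in \PP^1(k_0(u))$ for this valuation (see Appendix \ref{sec: app}). By Lemma \ref{lem: newton}, it is enough to show that $J_\gamma(0)\approx J_\gamma(\infty)$ for each $\gamma$. This is clear if $J_\gamma=\infty$, so we assume $J_\gamma\neq\infty$.

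Let $e\geq 1$ be minimal with $e\gamma\in \Gamma_F$. After a monomial change of $(a,b)$ in (\ref{eq: symbol}), we have $e\gamma=r\cdot v(b)$ for an integer $r$ prime to $e$. Then $u$ can be taken to be the residue of $t^e/b^r$, and we use the same letter for this function. Choose integers $f,s$ with $es-rf=1$ and put $\pi=b^st^{-f}$. Then
\begin{equation}\label{eq: b}
b=\pi^eu^f,
\end{equation}
and the values of $a$ and $\pi$ form a basis of the value group of $w_\gamma$.

The image of $h$ may lie in the boundary of $Y$. However, $Y$ is smooth, so the $F(t)$-point $h$ lifts to an $F(t)[[z]]$-point whose generic point lies in $\Ell_d(X)$. This gives a curve $C$ on $X$ over $F(t)((z))$ whose $j$-invariant specializes to $J$ at $z=0$. Let $K$ be the henselization of $F(t)((z))$ for the composite of the $z$-adic valuation with $w_\gamma$. Then $\overline{K}=k_0(u)$, the values of $z,a,\pi$ form a basis of $\Gamma_K$, and $j(C)$ reduces to $J_\gamma$.

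Since $e$ and $f$ are coprime, (\ref{eq: b}) shows that $(b)$ has order $n$ in $\HH^1(K)$. The coefficient of the value of $a$ is a homomorphism on $\Gamma_K$ that vanishes on the value of $b$. So Lemma \ref{lem: reduction} below applies. It gives a point $y\in Y_1(n)(k_0(u))$ with $j(y)=J_\gamma$ and
\[0=(b)\cup y^*\tau= (\pi)\cup e\cdot y^*\tau+f\cdot (u)\cup y^*\tau\quad\mbox{in }\HH^2(K).\]
By Lemma \ref{lem: kunneth}, both $e\cdot y^*\tau$ and $f\cdot(u)\cup y^*\tau$ vanish over $k_0(u)$. Thus $y$ is a link, which proves (\ref{eq: claim}).

Next, any elliptic curve over $k_0$ with rational $d$-torsion lifts to an elliptic curve over $\OO_F$, and the $d$-torsion of the lift is rational by Hensel's lemma. By Lemma \ref{lem: points}, the $j$-invariant of such a curve over $k_0$ is then equal to $\rho(C)$ for some $C\in \Ell_d(X)(F)$.

We can now prove (\ref{thm: eleven}). As $X_1(n)$ has positive genus, every link is a constant morphism, and $\approx$ is equality. So $\rho$ is constant on $R$-equivalence classes. When $k_0=\kappa$, its image contains $\mathbb{A}^1(\kappa)$ by the previous paragraph.

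For (\ref{thm: seven}), we take $d=n$. Let $k_0$ be the union of the function fields of the powers $X(n)^N$ over $\kappa$, and let $k_i\subset k_0$, for $i\geq 1$, be the function field of the $i$th factor.

We first describe the points of $X(n)(k_0)$ that are not defined over $\kappa$. Embed $X(n)$ in its Jacobian. A rational map from $X(n)^N$ to an abelian variety is a morphism, and it is a sum of morphisms $g_i$ from the factors. Suppose that its image is $X(n)$. If two of the $g_i$ were nonconstant, then $X(n)$ would be stable under infinitely many translations, which is impossible in genus at least two. So the map is a projection followed by a nonconstant self-map of $X(n)$. By Riemann--Hurwitz, this self-map is purely inseparable (an isomorphism in characteristic zero).

Let $\theta\in \HH^1(Y_1(n))$ be the class given by Lemma \ref{lem: theta} below. The kernel of restriction from the function field of $X_1(n)$ to that of $X(n)$ is generated by $\tau$, so $\theta$ is nonzero over the latter. For $x\in X_1(n)(k_0)$, put $\theta(x)=x^*\theta\in \HH^1(k_0)$ if $x$ is not a cusp and $\theta(x)=0$ otherwise. Define $\tau(x)$ in the same way. If $\tau(x)=0$ then $x$ lifts to $X(n)(k_0)$, so exactly one of the following holds:
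\begin{itemize}[leftmargin=*]
\item $j(x)\in \PP^1(\kappa)$ and $\theta(x)=0$;
\item for some $i\geq 1$, we have $j(x)\in k_i\setminus \kappa$ and $\theta(x)$ comes from a nonzero class in $\HH^1(k_i)$.
\end{itemize}
Since $\kappa$ is algebraically closed, finite extensions of the different fields $k_i$ remain fields over $k_0$ and are linearly disjoint there. So the map $\bigoplus_{i\geq 1} \HH^1(k_i)\rightarrow \HH^1(k_0)$ is injective. Hence $\theta(x)$ determines which case occurs, and it determines $i$ in the second case.

By Lemma \ref{lem: recip} below, the class $\tau$ vanishes at both ends of any link, and $\theta$ takes the same value at the two ends. Therefore each of the pairwise disjoint sets $k_i\setminus \kappa$ is a union of classes for $\approx$. The universal elliptic curve over $k_i$ has rational $n$-torsion, so there is a curve $C_i\in \Ell_n(X)(F)$ with $\rho(C_i)\in k_i\setminus\kappa$. By (\ref{eq: claim}), no two of the $C_i$ are $R$-equivalent.

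Finally, suppose that the identity of a dense open $U\subset \Ell_n(X)$ factors through an open subset of an affine space. Joining points by lines shows that any two points of $U(F)$ are $R$-equivalent in $Y$. The element $j(C_i)$ is transcendental over $k$, because its residue is transcendental over $\kappa$. So $U_F$ meets the fiber of $j$ through $C_i$. This fiber is an orbit of the rational group $\mathrm{Aut}(X_F)$, so we can move $C_i$ into $U(F)$ without changing $\rho(C_i)$. Doing so for $i=1,2$ contradicts (\ref{eq: claim}).
\end{proof}

\begin{cor}\label{cor: generic}
For any field $k$ of characteristic zero, the variety $\Ell_n(X_n^{gen})$ is stably rational if $3\leq n\leq 5$ and is not retract rational if $n\geq 7$.
\end{cor}

\begin{proof}
The first claim is Proposition \ref{prop: low}. For the second, apply Theorem \ref{thm: main} to the first algebra of Example \ref{exmp: ram}, with $\kappa$ an algebraic closure of $k$, and use Lemma \ref{lem: versal}.
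\end{proof}

\begin{cor}\label{cor: symbol}
Let $\kappa$ be algebraically closed of characteristic zero, let $k=\kappa(a,b)$, and let $X=\SB((a,b)_\zeta)$. Assume that $n=11$ or $n\geq 13$, and let $d$ be any positive multiple of $n$. Then:
\begin{enumerate}[leftmargin=*]
\item\label{cor: inf} the set $\cEll_d(X)(k)/R$ is infinite;
\item\label{cor: const} $\Ell_d(X)$ is not stably birational to a product $W_k\times Z$ with $W$ a variety over $\kappa$ and $Z$ a projective variety over $k$ homogeneous under a connected linear group;
\item\label{cor: wa} $\Ell_d(X)$ fails weak approximation for the pair consisting of the $a$-adic and $b$-adic valuations.
\end{enumerate}
\end{cor}

\begin{proof}
Put $F=\kappa((a))((b))$. By Lemma \ref{lem: points}, each $\lambda\in \kappa$ is the $j$-invariant of some $C_\lambda\in \Ell_d(X)(k)$. These points are pairwise inequivalent over $F$ by Theorem \ref{thm: main}, which gives (\ref{cor: inf}).

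Suppose that (\ref{cor: const}) fails. We can take $W$ smooth and projective, and it is then rationally connected. By the Lang--Nishimura lemma $Z$ has a rational point, so $Z$ is rational. For smooth projective varieties in characteristic zero, the set of $R$-equivalence classes is a stable birational invariant \cite[Proposition 10]{CTS}. Hence $W(F)/R$ is infinite. But specialization is bijective on $R$-equivalence classes for a smooth proper scheme over a henselian discrete valuation ring with separably rationally connected special fiber \cite[Theorem 2]{Kol04}. Applying this twice shows that $W(F)/R=W(\kappa)/R$ is a single point.

For (\ref{cor: wa}), let $C\in \Ell_d(X)(k)$. Consider any nontrivial valuation of $k$ that is monomial in $a,b$ with rational weights. After a change of $(a,b)$ by $\mathrm{SL}_2(\ZZ)$, the value of $a$ generates the value group and the residue field is $\kappa(b)$. Since $X_1(n)$ has positive genus, Lemma \ref{lem: reduction} shows that the reduction of $j(C)$ lies in $\PP^1(\kappa)$.

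Now apply Lemma \ref{lem: newton} to $J=j(C)$, with the variable $t=a$, over the field $\kappa(b)$ with its $b$-adic valuation. We have just seen that every $J_\gamma$ is constant, so they all equal the reduction of $J(0)$. Here $J_0$ is the $b$-adic reduction of $j(C)$, and $J(0)$ is the $a$-adic reduction, which is itself constant. So these two reductions agree. Hence $C$ cannot be close to both $C_0$ in the $a$-adic topology and $C_1$ in the $b$-adic topology.
\end{proof}

It remains to prove the three lemmas used above. The first describes the reduction of a genus one curve on a ramified Severi--Brauer variety.

\begin{lem}\label{lem: reduction}
Let $n\geq 5$ and let $d$ be a multiple of $n$. Let $(K,w)$ be a henselian valued field of characteristic zero such that $\overline{K}$ contains an algebraically closed field $\kappa$ in which $6d$ is invertible. Let $a,b\in K^\times$, and assume that:
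\begin{itemize}[leftmargin=*]
\item some homomorphism $\Gamma_K\rightarrow \ZZ/n\ZZ$ sends $w(a)$ to $1$ and $w(b)$ to $0$;
\item the class $(b)\in \HH^1(K)$ has order $n$.
\end{itemize}
Let $X=\SB((a,b)_\zeta)$ and let $C\in \Ell_d(X)(K)$ satisfy $w(j(C))\geq 0$. Then there is a point $y\in Y_1(n)(\overline{K})$ such that $j(y)$ is the reduction of $j(C)$ and $(b)\cup y^*\tau=0$ in $\HH^2(K)$.
\end{lem}

\begin{proof}
Note that $K$ contains all roots of unity of order invertible in $\kappa$.

\textit{A group action on the reduction.} Let $E$ be the Jacobian of $C$, and let $\Delta$ be the discriminant of a short Weierstrass equation for $E$. Since $j(E)$ is integral, $E$ has good reduction over $K(\Delta^{1/12})$. The geometric points $o\in C$ with $\OO(d\cdot o)\cong \OO_C(1)$ form a torsor under $E[d]$. Let $L/K$ be generated by $a^{1/n}$, $b^{1/n}$, $\Delta^{1/12}$, the points of $E[2d]$, and the points of this torsor. It is a finite, tame, Galois extension. Let $G$ be its Galois group. The inertia group $I\cong \mathrm{Hom}(\Gamma_L/\Gamma_K,\kappa^\times)$ is central in $G$, because $G$ fixes $\kappa$.

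Let $\mathcal{H}\subset \GL_n(K)$ be the Heisenberg group generated by a cyclic permutation matrix and $\mathrm{diag}(1,\zeta,\ldots,\zeta^{n-1})$. It is a central extension of $(\ZZ/n\ZZ)^2$ by the scalars $\mu_n$. The variety $X$ is the twist of $\PP^{n-1}$ by a homomorphism $G\rightarrow (\ZZ/n\ZZ)^2\subset \PGL_n(K)$ whose components are, up to order and sign, $(a)$ and $(b)$. Let $\tilde{G}$ be the pullback of $\mathcal{H}$ to $G$. This finite group acts semilinearly on the pair $(C_L,\OO_{C_L}(1))$, lifting the Galois action on $C_L$, and its subgroup $\mu_n$ acts faithfully by scalars.

Choose a point $o$ of the torsor above as origin. Then $C_L$ extends to an elliptic curve $\mathcal{C}$ over $\OO_L$, and $\OO_{C_L}(1)$ extends to $\mathcal{M}=\OO_{\mathcal{C}}(d\cdot o)$. The action of $G$ extends to $\mathcal{C}$. Indeed, translations extend, and an isomorphism between short Weierstrass equations with unit discriminants is a scaling by a unit.

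The action of $\tilde{G}$ extends to $\mathcal{M}$ as well. To see this, let $\tilde{g}\in \tilde{G}$ have image $g\in G$. The point $g^{-1}(o)$ is $d$-torsion, so $g^*\mathcal{M}\cong \mathcal{M}$. On the generic fiber, $\tilde{g}$ differs from such an isomorphism by a scalar in $L^\times$. The value of this scalar defines a homomorphism from the finite group $\tilde{G}$ to the torsion-free group $\Gamma_L$, and it is therefore zero.

We write $(\overline{C},M)$ for the special fiber of $(\mathcal{C},\mathcal{M})$, with its action of $\tilde{G}$, and $\overline{E}$ for the Jacobian of $\overline{C}$. The group $I$ acts on $\overline{C}$ by automorphisms over $\overline{L}$.

\textit{The point of order $n$.} By the first assumption, there is a $\sigma\in I$ with $\sigma(a^{1/n})=\zeta a^{1/n}$ and $\sigma(b^{1/n})=b^{1/n}$. Fix a lift $\tilde{\sigma}\in \tilde{G}$. The commutation relation in $\mathcal{H}$ gives
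\begin{equation}\label{eq: comm}
\tilde{g}\tilde{\sigma}\tilde{g}^{-1}=\chi(g)\tilde{\sigma}\quad \mbox{on $M$, for all } \tilde{g}\in \tilde{G}.
\end{equation}
Here $\chi:G\rightarrow \mu_n$ is the Kummer character of $b$ up to an automorphism of $\mu_n$. It is surjective by the second assumption.

Suppose that $\sigma$ is not a translation of $\overline{C}$. Then its fixed scheme is nonempty of degree at most $4$. At a fixed point $x$, the element $\tilde{\sigma}$ acts on the fiber of $M$ by a root of unity $\lambda\in \kappa$. By (\ref{eq: comm}), it acts at the fixed point $g(x)$ by $\chi(g)^{-1}\lambda$. So there are at least $n\geq 5$ fixed points, a contradiction.

Thus $\sigma$ is the translation by a point $P\in \overline{E}(\overline{L})$, say of order $m$. We have $m\mid d$, because $\sigma$ preserves $M$. We also have $n\mid m$, because $\tilde{\sigma}^m$ acts by a root of unity in $\kappa$, so that (\ref{eq: comm}) gives $\chi^m=1$. Since $\sigma$ is central, $G$ fixes $P$. Put $Q=(m/n)P$. The pair $(\overline{E},Q)$ has no nontrivial automorphisms, so $I$ acts trivially on $\overline{E}$. The action of $G/I=\mathrm{Gal}(\overline{L}/\overline{K})$ descends this pair to a point $y\in Y_1(n)(\overline{K})$ with the required $j$-invariant.

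\textit{The cup product.} Let $T$ be the set of line bundles $N$ of degree $d/m$ on $\overline{C}$, up to isomorphism, such that
\[\bigotimes_{i\in \ZZ/m\ZZ}(\sigma^i)^*N\cong M.\]
Write $N=\OO((d/m)\cdot o)\otimes D$ with $D\in \overline{E}(\overline{L})$. The condition then says that $mD$ is a prescribed point of $\overline{E}[2]$. As $\overline{E}[2m]$ is rational over $\overline{L}$, the set $T$ is a torsor under $\overline{E}[m]$. It carries a compatible action of $G$.

For $N\in T$, cyclic permutation of the tensor factors defines a lift $\sigma_N$ of $\sigma$ to $M$ with $\sigma_N^m=1$. This lift does not depend on the chosen isomorphism with $M$. We have $\sigma_N=\epsilon(N)\tilde{\sigma}$ for a root of unity $\epsilon(N)\in \kappa$. Since $\tilde{g}\sigma_N\tilde{g}^{-1}=\sigma_{gN}$, relation (\ref{eq: comm}) yields
\[\epsilon(gN)=\chi(g)\epsilon(N).\]

For $D\in \overline{E}[m]$, we have $\epsilon(N\otimes D)=\psi(D)\epsilon(N)$, where $\psi(D)$ is the scalar by which cyclic permutation acts on the trivial bundle $\bigotimes_i(\sigma^i)^*D$. The map $\psi:\overline{E}[m]\rightarrow \mu_m$ is a $G$-invariant homomorphism. We have $\psi(D)=1$ exactly when the norm of $D$ to $\overline{C}/\langle\sigma\rangle$ is trivial. On Jacobians this norm is the quotient map $\overline{E}\rightarrow \overline{E}/\langle P\rangle$, so $\ker\psi=\langle P\rangle$.

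Now fix $N\in T$. The cocycle $g\mapsto gN\otimes N^{-1}$ takes values in $\psi^{-1}(\mu_n)=\langle P\rangle+\overline{E}[n]$, and $\psi$ maps it to $\chi$. Consider the exact sequences of Galois modules over $K$
\[\begin{array}{ccccccccc}
0&\rightarrow&\langle Q\rangle&\rightarrow&\overline{E}[n]&\xrightarrow{\psi}&\mu_n&\rightarrow&0\\
&&\cap&&\cap&&\|&&\\
0&\rightarrow&\langle P\rangle&\rightarrow&\psi^{-1}(\mu_n)&\xrightarrow{\psi}&\mu_n&\rightarrow&0.
\end{array}\]
The coboundary of $\chi$ vanishes for the lower row. The map from $\HH^2(K,\langle Q\rangle)$ to $\HH^2(K,\langle P\rangle)$ is injective, since it is identified with the inclusion $\mathrm{Br}(K)[n]\subset \mathrm{Br}(K)[m]$. So the coboundary of $\chi$ vanishes for the upper row too. Up to a unit modulo $n$, that coboundary is $(b)\cup y^*\tau$.
\end{proof}

The other two lemmas concern only modular curves. Let $\Theta\subset \HH^1(Y_1(n))$ be the subgroup of classes that become a multiple of $\tau$ over the completion $\kappa((q))$ at each cusp. The multiple may depend on the cusp. The pullback of such a class to $Y(n)$ is unramified on $X(n)$. As before, the value of a class at a cusp is defined to be zero.

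\begin{lem}\label{lem: recip}
Let $y$ be a link over $k_0$. Then $\tau(y(0))=\tau(y(\infty))=0$, and $\theta(y(0))=\theta(y(\infty))$ in $\HH^1(k_0)$ for every $\theta\in \Theta$.
\end{lem}

\begin{proof}
Let $e$ and $f$ be as in Definition \ref{defn: link}, and put
\[\eta=e\cdot y^*\theta\in \HH^1(k_0(u)),\qquad \beta=f\cdot (u)\cup y^*\theta\in \HH^2(k_0(u)).\]
Let $x$ be a closed point of $\PP^1_{k_0}$. If $y(x)$ is a cusp, then $y^*\theta$ is a multiple of $y^*\tau$ over the completion at $x$, so both $\eta$ and $\beta$ vanish over this completion. If $y(x)$ is not a cusp, then $y^*\theta$ is unramified at $x$.

Hence $\eta$ is unramified everywhere, and its values at $0$ and $\infty$ are $e\cdot \theta(y(0))$ and $e\cdot\theta(y(\infty))$. The class $\beta$ is unramified away from $0$ and $\infty$, where its residues are $f\cdot \theta(y(0))$ and $-f\cdot \theta(y(\infty))$. By Faddeev's exact sequence \cite[Part I, \S9]{GMS}, an unramified class on $\PP^1$ is constant, and the corestrictions of the residues of any class sum to zero. So $\theta(y(0))-\theta(y(\infty))$ is killed by the coprime integers $e$ and $f$, and it vanishes.

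If $\theta=\tau$, then $\eta$ and $\beta$ are zero. In this case each of the two values is killed by both $e$ and $f$.
\end{proof}

\begin{lem}\label{lem: theta}
If $n\geq 7$, then there is a class $\theta\in \Theta$ that is not a multiple of $\tau$.
\end{lem}

\begin{proof}
The cusps of $X_1(n)$ correspond to the vectors $(r,s)$ of order $n$ in $(\ZZ/n\ZZ)^2$, modulo sign and the map $(r,s)\mapsto (r+s,s)$, see \cite[\S3.8]{DS}. The cusp $(r,s)$ has width $n/\gcd(s,n)$, and every cusp of $X(n)$ has width $n$. So the residue of $\tau$ at $(r,s)$ has order $\gcd(s,n)$.

In particular, $\tau$ generates $\HH^1(\kappa((q)))=\ZZ/n\ZZ$ at the $\varphi(n)/2\geq 2$ cusps with $s=0$. Fix two of them, $x_1$ and $x_2$. There is a third cusp $x_3$ where $\tau$ is ramified. If $n$ is prime, this is because $\varphi(n)/2\geq 3$. Otherwise we take $x_3=(1,\ell)$ for a prime $\ell$ dividing $n$.

Any collection of residues with sum zero comes from a class in $\HH^1(Y_1(n))$. Let $\theta$ have residue $1$ at $x_1$, residue $-1$ at $x_2$, and no other residues. Then $\theta\in \Theta$. If $\theta=c\tau$, then the residue at $x_1$ shows that $c$ is a unit modulo $n$. But then $\theta$ would be ramified at $x_3$.
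\end{proof}

\begin{rmk}
For $n=6$, the curve $X_1(6)$ is rational and the nonzero residues of $\tau$ have orders $2$, $3$, and $6$. So $\Theta$ is generated by $\tau$, and our method gives no obstruction. We do not know whether $\Ell_6(X_6^{gen})$ is retract rational.
\end{rmk}

\appendix
\section{On valuations}\label{sec: app}
We record two standard facts in the form used above.

\begin{lem}\label{lem: kunneth}
Let $K$ be a henselian valued field such that $\overline{K}$ contains an algebraically closed field in which $n$ is invertible. Suppose that the values of $\pi_1,\ldots,\pi_r\in K^\times$ form a basis of $\Gamma_K$. Then $\HH^*(K)$ is a free $\HH^*(\overline{K})$-module on the products $(\pi_{i_1})\cup\cdots\cup(\pi_{i_s})$ with $i_1<\cdots<i_s$.
\end{lem}

\begin{proof}
The wild inertia group has order prime to $n$, so it does not affect the cohomology. A compatible choice of roots of the $\pi_i$ identifies the tame Galois group of $K$ with the product of the absolute Galois group of $\overline{K}$ and $r$ copies of $\prod_\ell\ZZ_\ell$, where $\ell$ runs over the primes invertible in $\overline{K}$, cf.\ \cite[Chapter 5]{EP}. The classes $(\pi_i)$ are the projections to these copies modulo $n$. The claim is now the K\"unneth formula.
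\end{proof}

Let $(F,v)$ be any valued field and let $\gamma\in \Gamma_F\otimes \QQ$. The \textit{monomial valuation} $w_\gamma$ on $F(t)$ is defined on polynomials by
\[w_\gamma\Big(\sum_i c_it^i\Big)=\min_i\,(v(c_i)+i\gamma).\]
Its value group is $\Gamma_F+\ZZ\gamma$. Let $e\geq 1$ be minimal with $e\gamma\in \Gamma_F$, and choose $c\in F^\times$ with $v(c)=e\gamma$. The residue field of $w_\gamma$ is the rational function field $\overline{F}(u)$, where $u$ is the residue of $t^e/c$. For $J\in \PP^1(F(t))$, we write $J_\gamma\in \PP^1(\overline{F}(u))$ for the reduction of $J$. Its values at $u=0$ and $u=\infty$ do not depend on $c$.

\begin{lem}\label{lem: newton}
For any $J\in \PP^1(F(t))$, there is a sequence $\lambda_0,\ldots,\lambda_N$ in $\PP^1(\overline{F})$ with the following properties:
\begin{enumerate}[leftmargin=*]
\item $\lambda_0$ and $\lambda_N$ are the reductions of $J(0)$ and $J(\infty)$;
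\item each pair $(\lambda_{l-1},\lambda_l)$ equals $(J_\gamma(0),J_\gamma(\infty))$ for some $\gamma$;
\item for every $\gamma$, the point $J_\gamma(0)$ is one of the $\lambda_l$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $J$ in homogeneous coordinates as $\sum_i c_it^i$ with $c_i\in F^2$. When $c_i\neq 0$, let $v(c_i)$ be the least value of its coordinates and let $\overline{c}_i\in \PP^1(\overline{F})$ be the reduction of the point $[c_i]$. Let $i_0<\cdots<i_N$ be the indices of the vertices of the Newton polygon of the points $(i,v(c_i))$, and put $\lambda_l=\overline{c}_{i_l}$. Then $J(0)=[c_{i_0}]$ and $J(\infty)=[c_{i_N}]$, which gives (1).

Given $\gamma$, let $S_\gamma$ be the set of indices minimizing $v(c_i)+i\gamma$, and let $i'$ and $i''$ be its least and greatest elements. The indices in $S_\gamma$ are congruent modulo $e$. Homogeneous coordinates for $J_\gamma$ are given by a polynomial in $u$ whose terms have degrees $(i-i')/e$ for $i\in S_\gamma$, with coefficients that are nonzero vectors representing the points $\overline{c}_i$. Hence $J_\gamma(0)=\overline{c}_{i'}$ and $J_\gamma(\infty)=\overline{c}_{i''}$. Both $i'$ and $i''$ index vertices, and every pair of consecutive vertices occurs for some $\gamma$. This proves (2) and (3).
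\end{proof}

\end{document}
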